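# Mean curvature flow out of clusters with non-regular edges

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth mean curvature flows with triple edges starting from clusters whose sheets meet along closed edges at arbitrary nonzero angles, in every dimension and codimension. The angles may vary along the edges. Each continuous family of expanding networks in the normal spaces is the initial profile of exactly one flow. Such a family always exists for triple edges, and in codimension one it exists for untwisted edges of any multiplicity. The proof rests on a maximal regularity estimate, obtained by freezing an operator-valued coefficient along the edge.

**Contents.** 1. Introduction. 2. Maximal Hölder regularity at a singular initial time. 3. Expanding networks and their Jacobi operators. 4. The flow out of a cluster with edges. 5. Application: Arbitrary angles and higher multiplicities.

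## 1. Introduction

Let $2\le n<d$ and $m=d-n+1$. Let $M$ be a smooth compact $n$-manifold with boundary, possibly disconnected, and let $X:M\to\mathbb R^d$ be a smooth immersion. We call $\Sigma=X(M)$ a *cluster* if:

- $E=X(\partial M)$ is a closed embedded $(n-1)$-manifold, and $X:\partial M\to E$ is a covering with at least two points in each fibre;
- $X$ maps $M\setminus\partial M$ injectively into $\mathbb R^d\setminus E$;
- for each $z\in E$, the inward unit conormals $\omega_b\in(T_zE)^\perp$, $b\in X^{-1}(z)$, are distinct.

The set $E$ is the *edge*, and the number of conormals at $z$ is its *multiplicity* there. A *triple* cluster has multiplicity three at every edge point. It is *regular* if moreover $\omega_1+\omega_2+\omega_3=0$ along $E$, that is, if the sheets meet at $120^\circ$.

A *family* is a smooth map $X:M\times I\to\mathbb R^d$ whose time slices are triple clusters $\Sigma_t$, with edges $E_t$, such that the identifications on $\partial M$ do not depend on $t$. It is a *regular flow* if
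$$
(\partial_tX)^\perp=H\quad\text{on }M,\qquad \omega_1+\omega_2+\omega_3=0\quad\text{on }E_t. \tag{1.1}
$$
Here $H$ is the mean curvature vector. The second fundamental form is denoted by $A$.

A *blow-up sequence* of a family defined on $(0,T]$ is a sequence
$$
\lambda_j^{-1}(\Sigma_{\lambda_j^2t}-p_j),\qquad p_j\in\mathbb R^d,\quad\lambda_j\downarrow0 .
$$
As limits we also admit families $X:M\times(0,\infty)\to\mathbb R^d$ with $M$ empty or noncompact and $(X,t)$ proper. Convergence is always smooth up to the edges and of multiplicity one. Thus, near any compact subset of $\mathbb R^d\times(0,\infty)$, the terms of the sequence are eventually parametrised one-to-one over open subsets of $M\times(0,\infty)$. These parametrisations preserve time, boundary and identifications, and tend to $X$ in $C^\infty$.

A curve in $\mathbb R^m$ is *expanding* if its curvature vector is $\kappa=x^\perp/2$. Each unbounded end of such a curve is asymptotic to a ray from the origin (Lemma 3.1). An *expander* $\mathcal N$ is a finite union of embedded expanding segments, half-lines and complete curves with distinct asymptotic directions. They may meet only at their end points, and at each end point three of them meet with unit tangents summing to zero. Then $\mathbb R^{n-1}\times\sqrt t\,\mathcal N$ is a regular flow.

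A *resolution* of a cluster $\Sigma_0$ assigns to each $z\in E$ an expander $\mathcal N_z\subset(T_zE)^\perp$ whose asymptotic directions are the conormals at $z$. Locally in $z$, the combinatorial type is required to be constant and the arcs to vary continuously in $C^1_{loc}$. Our main result is the following.

**Theorem 1.1 (Flow out of an edge).** *Let $\Sigma_0$ be a cluster with edge $E$, and let $\{\mathcal N_z\}_{z\in E}$ be a resolution. There exist $T>0$ and a regular flow $(\Sigma_t)_{0<t\le T}$ such that:*

**(a)** *as $t\to0$, $\Sigma_t\to\Sigma_0$ in the Hausdorff distance, and the area measures converge weakly;*

**(b)** *whenever $z_j\to z$ in $E$ and $\lambda_j\downarrow0$,*
$$
\lambda_j^{-1}(\Sigma_{\lambda_j^2t}-z_j)\longrightarrow T_zE+\sqrt t\,\mathcal N_z .
$$

*Two regular flows satisfying* (a) *and* (b) *coincide on their common interval of existence. Moreover $\sup_{\Sigma_t}|A|\le Ct^{-1/2}$, and $E_t$ is within Hausdorff distance $Ct$ of the set $\{z+\sqrt t\,x: z\in E,\ x\text{ a junction of }\mathcal N_z\}$.*

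The method adapts an idea of Roidos [15]. He treats the Laplacian on a manifold with edges as the sum of an operator along the edge and a non-commuting family of cross-sectional operators. Freezing the point of the edge makes the two summands commute, and a large spectral shift absorbs the errors. In our problem the linearisation, in self-similar normal variables, is to leading order
$$
t\,\partial_tw=t\,\Delta_Ew+\mathcal J_zw, \tag{1.2}
$$
where $\mathcal J_z$ is the Jacobi operator of $\mathcal N_z$.

The abstract theorem of [15] does not apply to (1.2). The domain of $\mathcal J_z$ varies with $z$, and a spectral shift would change the order of vanishing of $w$ at $t=0$. We use instead the small factor $t$ in front of $\Delta_E$, together with the bound $\mathcal J_z\le-1$ in a Gaussian $L^2$-space. The frozen problems are combined by a scaling argument in the manner of Simon [18].

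This part of the proof is not tied to edges. A normal field $u$ along a family has three values $u_1,u_2,u_3$ at each $z\in E_t$. We call it *compatible* if these are the projections of one vector $V\in(T_zE_t)^\perp$ onto the normal spaces of the three sheets. The vector $V$ is then unique. Set
$$
Lu=\nabla_tu-\Delta u-\sum_{a,b}\langle A_{ab},u\rangle A_{ab},\qquad
Bu=\sum_{i=1}^3\big(\nabla_{\omega_i}u_i+\langle V,\omega_i\rangle A(\omega_i,\omega_i)\big). \tag{1.3}
$$
All derivatives use the normal connection, $\nabla_t$ is taken along the normal velocity, and $A_{ab}$ refers to an orthonormal frame. A regular flow on $(0,\infty)$ is *rigid* if zero is the only compatible classical solution on $0<t\le1$ of
$$
Lu=0,\qquad Bu=0,\qquad \sup t^{-1/2}|u|<\infty .
$$

**Theorem 1.2.** *Let $(\bar\Sigma_t)_{0<t\le T_0}$ be a family of compact triple clusters. Assume that every blow-up sequence has a subsequence converging to a rigid regular flow, possibly empty. Then there is a regular flow $(\Sigma_t)_{0<t\le T}$ with the same blow-ups: whenever a blow-up sequence of $\bar\Sigma$ converges, the corresponding sequence of $\Sigma$ converges to the same limit. Two regular flows with this property coincide on their common interval of existence.*

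To apply Theorem 1.1 one has to find a resolution. No restriction on the angles is needed in the first two of the following cases.

**Theorem 1.3.** *A cluster $\Sigma_0$ has a resolution, and hence is the initial value of a regular flow, in each of the following cases.*

**(i)** *The multiplicity is everywhere at most three. There is then exactly one resolution whose expanders have at most one junction.*

**(ii)** *$d=n+1$, and the covering $\partial M\to E$ is trivial over each component of $E$. The multiplicities are arbitrary.*

**(iii)** *$\Sigma_0=\partial\Omega_1\cup\partial\Omega_2$, where $\Omega_1,\Omega_2\subset\mathbb R^{n+1}$ are smooth bounded domains with transversal boundaries, and the interior angle $\vartheta$ of $\Omega_1\cap\Omega_2$ satisfies either $\vartheta<2\pi/3$ on all of $E$ or $\vartheta>\pi/3$ on all of $E$. The expanders can be chosen connected. If both inequalities hold, there are two such resolutions, and they generate different flows.*

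For regular initial data, short time existence is due to Bronsard and Reitich [1] in the plane. In higher dimensions it is due to Freire [4] for graphs, to Depner, Garcke and Kohsaka [2], and to Schulze and White [17]. Hypersurfaces with edges of multiplicity two are covered by Ecker and Huisken [3]. Kim and Tonegawa [8] construct weak solutions from much rougher data.

For non-regular planar networks, expanders were found by Schnürer and Schulze [16] and by Mazzeo and Sáez [14]. Ilmanen, Neves and Schulze [7] and Lira, Mazzeo, Pluda and Sáez [12] glued them into the initial network to start the flow. We take the use of expanders from these papers. Liao [11] studies self-similar flows out of multiphase cones in $\mathbb R^3$, and Lavoyer [10] treats a related gluing problem along a curve for the Ricci flow.

Hensel and Laux [5, Section 1] record as open the construction of regular solutions from non-regular surface clusters, and note that the planar gluing does not carry over directly. The related problem of restarting the flow in higher dimensions is listed in [13, Section 1]. Theorems 1.1 and 1.3(i) settle the former problem for clusters with triple edges. To our knowledge, all earlier constructions of smooth flows from general clusters of this kind assume the angle condition at $t=0$.

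Three limitations should be stated. Initial clusters with vertices, where several edges meet, are not treated. The expanders in (ii) are disconnected when the multiplicity is at least four, so chambers may merge, and we do not claim that connected resolutions always exist. Finally, uniqueness is proved only among flows with the prescribed profile (b).

Section 2 contains the linear estimate and the proof of Theorem 1.2. Section 3 studies the cross-sectional operators. Theorem 1.1 is proved in Section 4, and Theorem 1.3 in Section 5.

## 2. Maximal Hölder regularity at a singular initial time

Fix $\alpha\in(0,1)$, and write $C^{l+\alpha}$ for the parabolic Hölder space $C^{l+\alpha,(l+\alpha)/2}$.

Near an edge point, Fermi coordinates on the three sheets turn $(u_1,u_2,u_3)$ into one vector function on a half-ball $\{r\ge0\}$. Let $P$ be the orthogonal projection of the direct sum of the three normal spaces onto the compatible triples. Compatibility reads $(I-P)u=0$ at $r=0$. The map $(w_1,w_2,w_3)\mapsto\sum w_i$ is the adjoint of the injective map sending $V$ to its three projections. Hence prescribing $Bu$ amounts to prescribing $P\partial_ru$, up to a term of order zero.

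The frozen principal problem therefore splits into a Dirichlet problem and a Neumann problem for the heat equation. In particular it satisfies the complementing condition. After the usual localisation, the Schauder theory of parabolic systems gives the following.

**Theorem 2.1 (Solonnikov [19, Theorems 4.9 and 4.11]).** *Consider a family of compact triple clusters on $[t_1,t_2]$. Let $g_1\in C^\alpha$ be a normal field, and let $g_2\in C^{1+\alpha}$ be a field along the edge and normal to it, both vanishing near $t_1$. There is a unique compatible $u\in C^{2+\alpha}$ with $u(t_1)=0$, $Lu=g_1$ and $Bu=g_2$, and it depends boundedly on $(g_1,g_2)$.*

*On nested coordinate cylinders or half-cylinders $Q'\subset Q$ with the same final time, compatible fields satisfy*
$$
|u|_{2+\alpha;Q'}\le C\big(|Lu|_{\alpha;Q}+|Bu|_{1+\alpha;Q}+\sup_Q|u|\big).
$$
*Here $C$ depends only on the cylinders, the parabolicity and complementing constants, and the Hölder norms of the coefficients.*

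The operators (1.3) arise as follows.

**Lemma 2.2.** *Let $X$ be a family and $e=(\partial_tX)^\perp-H$. Let $U=u+Y$ be a variation field, with $u$ normal and $Y$ tangential, which takes a common value $V\perp E_t$ at identified boundary points. Then the normal part of the variation of $e$ is $Lu+\nabla_Ye$. The part normal to $E_t$ of the variation of $\sum\omega_i$ is $Bu$.*

*Proof.* The field $e$ does not depend on the parametrisation, so $Y$ contributes $\nabla_Ye$. For the contribution of $u$ we may assume locally that $\partial_tX$ is normal. The normal parts of the variations of $(\partial_tX)^\perp$ and $H$ are then $\nabla_tu$ and $\Delta u+\sum\langle A_{ab},u\rangle A_{ab}$.

The variation of $\omega_i$ is orthogonal to $\omega_i$. Its part normal to $E_t$ is therefore its part normal to the sheet, namely $(\partial_{\omega_i}U)^\perp=\nabla_{\omega_i}u_i+A(\omega_i,Y)$. On the boundary, $Y=\langle V,\omega_i\rangle\omega_i$. ∎

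**Proof of Theorem 1.2.** Let $\bar X:M\times(0,T_0]\to\mathbb R^d$ parametrise $\bar\Sigma$. The operators $L,B$ and the edges $E_t$ refer to $\bar X$.

*Step 1 (Uniform charts and norms).* Let $D_\rho$ denote either a ball of radius $\rho$ in $\mathbb R^n$, or three half-balls of that radius with their flat boundaries identified. A *chart at time $t_0$* is an embedding
$$
\varphi:D_2\times[\tfrac14,1]\to M\times(0,T_0],\qquad\varphi(y,s)=(q(y,s),t_0s),
$$
respecting boundary and identifications. We require that $t_0^{-1/2}\bar X\circ\varphi$ has derivatives of orders $1$ to $6$ bounded by $C_0$, and spatial differential bounded below by $C_0^{-1}$.

For suitable $C_0$ and $T_1$, every point $(q,t_0)$ with $t_0\le T_1$ lies in $\varphi(D_{1/2}\times\{1\})$ for some chart. Otherwise, blow up along a sequence of points where this fails with $C_0\to\infty$ and $t_0\to0$. A chart of the limit transfers to the terms of the sequence, which is a contradiction.

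By the same argument, after decreasing $T_1$, the boundary has a geodesic collar of width $2\rho_0\sqrt t$ for a fixed $\rho_0>0$. Its rescaled Fermi coordinates are uniformly controlled in the charts.

Let $\|v\|_{l+\alpha,T}$ be the supremum of the $C^{l+\alpha}$-norms of $v\circ\varphi$ on $D_1\times[\frac12,1]$, over all charts at times $t_0\le T$. For fields along the edge use the flat boundary. By a covering argument, replacing $D_1\times[\frac12,1]$ with $D_2\times[\frac14,1]$ gives an equivalent norm, uniformly in $T$. Define Banach spaces $\mathbb E_T$ of compatible normal fields and $\mathbb F_T$ of data by
$$
\|u\|_{\mathbb E_T}=\|t^{-1/2}u\|_{2+\alpha,T},\qquad
\|(g_1,g_2)\|_{\mathbb F_T}=\|t^{1/2}g_1\|_{\alpha,T}+\|g_2\|_{1+\alpha,T}.
$$
Put $\mathcal L=(L,B)$. The local estimate of Theorem 2.1 gives
$$
\|u\|_{\mathbb E_T}\le C\big(\|\mathcal Lu\|_{\mathbb F_T}+\sup t^{-1/2}|u|\big), \tag{2.1}
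$$
with $C$ independent of $T\le T_1$.

*Step 2 (Freezing).* We claim that there are $T_2,C_1>0$ such that
$$
\|u\|_{\mathbb E_T}\le C_1\|\mathcal Lu\|_{\mathbb F_T},\qquad u\in\mathbb E_T,\quad T\le T_2. \tag{2.2}
$$
If not, there are $T_j\to0$ and $u_j\in\mathbb E_{T_j}$ of norm one with $\|\mathcal Lu_j\|_{\mathbb F_{T_j}}\to0$. By (2.1) there are points $(q_j,t_j)$ with $|u_j(q_j,t_j)|\ge c\sqrt{t_j}$, where $c>0$.

Blow up with $p_j=\bar X(q_j,t_j)$ and $\lambda_j=\sqrt{t_j}$. A subsequence converges to a rigid flow. The fields $u_j/\lambda_j$ are defined for rescaled times $0<t\le1$, are bounded by $\sqrt t$, and are locally bounded in $C^{2+\alpha}$. A further subsequence converges to a compatible solution of $Lu=0$, $Bu=0$ with $|u|\le\sqrt t$. This solution is nonzero at time $1$, contradicting rigidity.

*Step 3 (Surjectivity).* Let $g\in\mathbb F_T$. Take a smooth function $\zeta$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. The data $\zeta(t/\delta)g$ are bounded in $\mathbb F_T$, uniformly in $\delta>0$. Solve with these data by Theorem 2.1, starting from zero at time $\delta/2$, and extend by zero.

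The solutions belong to $\mathbb E_T$ and are bounded there by (2.2). As $\delta\to0$, a subsequence converges locally to some $u\in\mathbb E_T$ with $\mathcal Lu=g$. Thus
$$
\mathcal L:\mathbb E_T\to\mathbb F_T\ \text{ is an isomorphism and }\ \|\mathcal L^{-1}\|\le C_1,\qquad T\le T_2. \tag{2.3}
$$

*Step 4 (The nonlinear equation).* A normal displacement needs a tangential correction to keep the sheets attached. We use a variant of the parametrisation in [2] which is local in the folded variables, as in the hodograph method of [9].

Let $b_1,b_2,b_3$ lie over $z\in E_t$, and let $(b_i,r)$ be the point of the collar at distance $r$ from $b_i$. Let $\pi$ be the projection onto $(T_zE_t)^\perp$, and put $S=3I-\sum\omega_i\otimes\omega_i$ on this space. For a regular cluster $S\ge\frac32$, so $S$ is uniformly invertible for small $t$. Fix a cut-off function $\chi$ supported in $[0,\rho_0)$ and equal to $1$ near $0$. Set
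$$
V(z,r)=S^{-1}\pi\sum_{i=1}^3u(b_i,r),
$$
$$
\Gamma u(b_i,r)=u(b_i,r)+\chi(r/\sqrt t)\,\langle V(z,r),\omega_i\rangle\,\partial_r\bar X(b_i,r),
$$
and $\Gamma u=u$ outside the collar.

The field $\Gamma u-u$ is tangential, and $\|t^{-1/2}\Gamma u\|_{2+\alpha,T}\le C\|u\|_{\mathbb E_T}$. If $u$ is compatible with vector $V$, then $V(z,0)=V$ and $\Gamma u(b_i,0)=V$ for each $i$. So $X=\bar X+\Gamma u$ respects the identifications.

Let $F_1(u)$ be the field $(\partial_tX)^\perp-H$ of $X$, projected onto the normal bundle of $\bar X$. Let $F_2(u)$ be the sum of the conormals of $X$, projected by $\pi$. For small $u$, these projections are injective on the normal spaces of $X$ and of its edge, respectively. Hence (1.1) is equivalent to $\mathcal F(u)=0$, where $\mathcal F=(F_1,F_2)$.

In rescaled charts, $F_1$ is a smooth function of the first time derivative and the first two space derivatives of $X$, and $F_2$ is a smooth function of its first space derivatives. So $\mathcal F$ is differentiable on a ball of fixed radius in $\mathbb E_T$, with values in $\mathbb F_T$, and
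$$
\|D\mathcal F(u)-D\mathcal F(0)\|\le C\|u\|_{\mathbb E_T}.
$$
Since all blow-up limits are regular flows,
$$
\varepsilon(T):=\|t^{1/2}F_1(0)\|_{1+\alpha,T}+\|F_2(0)\|_{1+\alpha,T}\longrightarrow0\qquad(T\to0).
$$
Lemma 2.2 gives $\|D\mathcal F(0)-\mathcal L\|\le C\varepsilon(T)$. By (2.3), there is a $\delta_0>0$ such that $u\mapsto u-\mathcal L^{-1}\mathcal F(u)$ is a contraction of the closed $\delta_0$-ball of $\mathbb E_T$, with constant $\frac12$, for all small $T$. Thus $\mathcal F$ has exactly one zero $u$ in this ball. The zeros for different $T$ are restrictions of one another, so
$$
\|u\|_{\mathbb E_T}\le C\varepsilon(T)\quad\text{for all small }T. \tag{2.4}
$$

*Step 5 (Smoothness and embeddedness).* In folded coordinates on the collar, $\mathcal F(u)=0$ is a system of differential equations and boundary conditions with smooth nonlinearities. Its linearisation at $u$ has principal part close to that of $\mathcal L$. It is therefore parabolic and satisfies the complementing condition.

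Schauder estimates for difference quotients in time and along the edge show that these derivatives of $u$ lie in $C^{2+\alpha}_{loc}$. Derivatives in $r$ are recovered from the equation, and iteration gives $u\in C^\infty$ for $t>0$. Away from the boundary one uses interior estimates.

Along a convergent blow-up sequence these estimates are uniform. By (2.4), the rescaled fields $\Gamma u$ tend to zero in $C^\infty_{loc}$. Hence $X$ has the same blow-ups as $\bar X$.

Locally, a $C^1$-small perturbation of a triple cluster which respects the identifications is again a triple cluster. Blowing up at a hypothetical sequence of double points thus shows that $X(\cdot,t)$ is a cluster for small $t$. This proves existence.

*Step 6 (Uniqueness).* Let $\Sigma'$ be a regular flow with the same blow-ups as $\bar\Sigma$. In rescaled charts at time $t_0$, its sheets and edges approach those of $\bar\Sigma$ uniformly as $t_0\to0$. We show that it is parametrised by some $\bar X+\Gamma u'$. Outside the collar, let $u'$ be the normal graph function.

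In the collar, extend the three sheets of $\Sigma'$ slightly beyond their edge, and write each as the zero set of a submersion into $\mathbb R^{d-n}$. For fixed $(z,r,t)$, require $(\bar X+\Gamma u')(b_i,r)$ to lie on the $i$-th extended sheet. These are $3(d-n)$ equations for the three normal vectors $u'(b_i,r)$. Since $\Gamma u'-u'$ is tangential, their Jacobian is close to an invertible block diagonal matrix. The implicit function theorem gives a unique small solution. It is smooth, and its rescaled $C^{2+\alpha}$-norm tends to zero with $t_0$.

At $r=0$, let $V\perp T_zE_t$ be the unique small vector for which $z+V$ lies on the edge of $\Sigma'_t$. Its three projections solve the equations. Hence $u'$ is compatible, and edge is mapped to edge. By $C^1$-closeness, each half-ball is mapped into the sheet itself, so $u'$ does not depend on the extensions. The image is all of $\Sigma'_t$ for small $t$, because blow-ups centred on $\Sigma'$ also agree with those of $\bar\Sigma$.

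Thus $\mathcal F(u')=0$ and $\|u'\|_{\mathbb E_T}\to0$. By Step 4, $u'=u$ for small times.

Finally, suppose that two regular flows agree up to a time $t_1>0$. Represent one over the other as above, by a smooth field $u$ vanishing for $t\le t_1$. Theorem 2.1 and Lemma 2.2 give $|u|_{2+\alpha}\le C|u|_{2+\alpha}^2$ on $[t_1/2,t_1+\delta]$, with $C$ independent of small $\delta$. This norm tends to zero with $\delta$, so $u=0$ for a further time. The flows therefore agree on their whole common interval. ∎

## 3. Expanding networks and their Jacobi operators

Put $f(x)=|x|^2/4$ on $\mathbb R^m$. Expanding curves are the geodesics of the complete metric $e^{2f}dx^2$. This viewpoint, and its use for existence and uniqueness of planar expanders, comes from [14] and [7]. We prove the facts that we need in any dimension.

A prime denotes differentiation by Euclidean arc length, and $\tau$ is the unit tangent. Along an expanding curve $\gamma$,
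$$
f'=\tfrac12\langle\gamma,\tau\rangle,\qquad f''=\tfrac12+|\kappa|^2. \tag{3.1}
$$
Hence $\gamma$ extends to a proper curve on $\mathbb R$, along which $|\gamma|^2$ is strictly convex.

**Lemma 3.1.** **(i)** *For large $\rho=|\gamma|$, each end of an expanding curve has the form $\rho\,\omega+\eta(\rho)$ with $|\omega|=1$. Both $\omega$ and $\eta$ depend smoothly on the initial point and tangent. The function $\eta$ and all its derivatives, in $\rho$ and in the initial data, are $O(e^{-\rho^2/5})$, locally uniformly in the data.*

**(ii)** *The curve lies in a plane through the origin, and $c=|\gamma^\perp|^2e^{2f}$ is constant. Suppose that $|\gamma|=s>0$ at some point, where $\tau$ makes an angle $\beta\in(0,\pi/2]$ with $\gamma$. The polar angle swept from that point to infinity is*
$$
\Psi(s,\beta)=\int_1^\infty\Big(\frac{\sigma^2e^{s^2(\sigma^2-1)/2}}{\sin^2\beta}-1\Big)^{-1/2}\frac{d\sigma}{\sigma}.
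$$
*This function increases in $\beta$. It decreases strictly from $\beta$ to $0$ as $s$ runs from $0$ to $\infty$.*

*Proof.* Differentiation shows that the skew matrix $\Omega=e^f(\tau\gamma^T-\gamma\tau^T)$ is constant. This gives planarity and the constancy of $c=\frac12|\Omega|^2$. On an outgoing part of the curve, $\theta=\gamma/\rho$ satisfies
$$
\theta'=\rho^{-2}e^{-\rho^2/4}\,\Omega\theta,\qquad\rho'=(1-c\rho^{-2}e^{-\rho^2/2})^{1/2}.
$$
Therefore $\theta(\rho)=\exp(-\Phi(\rho,c)\Omega)\,\omega$ for a unit vector $\omega$, where
$$
\Phi(\rho,c)=\int_\rho^\infty r^{-2}e^{-r^2/4}(1-cr^{-2}e^{-r^2/2})^{-1/2}\,dr .
$$
Evaluating at one fixed large radius shows that $\omega$ is smooth in the initial data, and (i) follows.

The polar angle in (ii) equals $\sqrt c\,\Phi(s,c)$ with $c=s^2e^{s^2/2}\sin^2\beta$. The substitution $r=s\sigma$ gives the formula, and the remaining assertions are read off from it. ∎

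The linearisation of $\kappa-x^\perp/2$ on normal fields is
$$
\mathcal Jw=\nabla^2w+f'\nabla w+\langle\kappa,w\rangle\kappa-\tfrac12w .
$$
Put $Dw=\nabla w+f'w=e^{-f}\nabla(e^fw)$. At an end point of an arc we always orient $\tau$ into the arc. The boundary operator at a junction is $Bw=\sum_i(\nabla w_i+\langle V,\tau_i\rangle\kappa_i)$.

**Lemma 3.2.** **(i)** *Let $w$ be a normal field on an expanding arc, which on unbounded ends is $O(e^{-|x|^2/5})$ together with its first two derivatives. Then*
$$
\int\langle\mathcal Jw,w\rangle e^f\le-\sum_{\text{end points}}e^f\langle Dw,w\rangle-\int\big(|Dw|^2+|w|^2\big)e^f. \tag{3.2}
$$

**(ii)** *For a compatible field at a junction of an expander,*
$$
\sum_{i=1}^3\langle Dw_i,w_i\rangle=\langle Bw,V\rangle. \tag{3.3}
$$

*Proof.* By (3.1),
$$
\mathcal Jw=\nabla(Dw)-w-\big(|\kappa|^2w-\langle\kappa,w\rangle\kappa\big). \tag{3.4}
$$
The last bracket has nonnegative inner product with $w$, so integration by parts gives (i).

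At a junction $x$ we have $w_i=V-\langle V,\tau_i\rangle\tau_i$, $2\kappa_i=x-\langle x,\tau_i\rangle\tau_i$ and $\sum\tau_i=0$. Hence
$$
\sum_i\tfrac12\langle x,\tau_i\rangle w_i=-\tfrac12\sum_i\langle x,\tau_i\rangle\langle V,\tau_i\rangle\tau_i=\sum_i\langle V,\tau_i\rangle\kappa_i .
$$
Thus $\sum Dw_i=Bw$. Since $\langle Dw_i,w_i\rangle=\langle Dw_i,V\rangle$, (ii) follows. ∎

So $\mathcal J\le-1$ in $L^2(e^f)$ under the junction conditions, on every expander. The first consequence is nondegeneracy.

**Lemma 3.3.** *Let $\mathcal N$ be an expander. Each small change of its asymptotic directions is realised by a unique nearby expander of the same type, which depends smoothly on the directions. In particular, every resolution is smooth in $z$.*

*Proof.* Consider first a single arc, and regard the direction of an unbounded end as its end point. Suppose that a variation through expanding curves fixes both end points to first order. Its normal part $w$ solves $\mathcal Jw=0$, vanishes at finite end points, and decays at infinite ones by Lemma 3.1. Then (3.2) gives $w=0$, so the variation is a reparametrisation.

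Segments, half-lines and complete curves form manifolds of dimensions $2m$, $2m-1$ and $2m-2$, and so do their pairs of end points. By the inverse function theorem, nearby arcs are smoothly parametrised by their end points.

It remains to solve for the junctions $x_v$. Let $G_v$ be the sum of the three unit tangents at $x_v$, regarded as a function of all junctions and directions. At a zero of $G$, fix the directions and vary the junctions by vectors $V_v$. The resulting normal field $w$ is compatible and solves $\mathcal Jw=0$. Moreover $\delta G_v=Bw$ at $x_v$, as in Lemma 2.2. Summing (3.2) over the arcs and using (3.3), we obtain
$$
\sum_ve^{f(x_v)}\langle\delta G_v,V_v\rangle\le-\int_{\mathcal N}|w|^2e^f. \tag{3.5}
$$
The right side is negative unless all $V_v$ vanish. Hence the differential of $G$ in the junctions is invertible, and the implicit function theorem applies. Embeddedness persists, by compactness on bounded sets and by Lemma 3.1 at infinity. ∎

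## 4. The flow out of a cluster with edges

We begin with the frozen problem, in which the edge is flat and the two operators on the right of (1.2) commute.

**Proposition 4.1.** *Static $n$-planes are rigid. For every expander $\mathcal N$, the flow $\mathbb R^{n-1}\times\sqrt t\,\mathcal N$ is rigid.*

*Proof.* On a plane, $u$ is a bounded solution of the heat equation with zero initial value, so it vanishes.

In the second case write $u(z,\sqrt t\,x,t)=\sqrt t\,w(z,x,t)$ for $x\in\mathcal N$. Then $w$ is bounded and compatible, and
$$
t(\partial_t-\Delta_z)w=\mathcal Jw,\qquad Bw=0. \tag{4.1}
$$

*Step 1 (Gaussian decay).* Choose $R$ so that $\mathcal N\cap\{|x|\ge R\}$ consists of ends on which $|\kappa|^2\le\frac14$. On these ends put
$$
\mathcal Pv=t(\partial_t-\Delta_z)v-v''-f'v'+\tfrac14v .
$$
By (4.1), $\mathcal P|w|\le0$ wherever $w\ne0$. By (3.1), $\mathcal Pe^{-f}=(f''+\frac14)e^{-f}>0$. The function $\psi=(1+|x|^2)^{1/64}$ satisfies $\psi''+f'\psi'\le\psi/16$ on the ends. Therefore
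$$
\Theta=t^{-1/8}(1+|z|^2+2nt)\,\psi
$$
satisfies $\mathcal P\Theta\ge(-\frac18-\frac1{16}+\frac14)\Theta>0$.

Choose $C$ with $|w|\le Ce^{-f}$ for $|x|\le R$, and let $v=|w|-Ce^{-f}-\delta\Theta$ with $\delta>0$. This function tends to $-\infty$ as $t\to0$ or $|z|+|x|\to\infty$. If it were positive somewhere, it would attain a positive maximum with $|x|>R$ and $0<t\le1$. At that point $w\neq0$ and $\mathcal Pv\ge v/4>0$, a contradiction. Letting $\delta\to0$ gives
$$
|w|\le Ce^{-f}. \tag{4.2}
$$

*Step 2 (The cross-sectional norm).* Let $\phi$ be a compactly supported cut-off function on $\mathcal N$, equal to $1$ for $|x|\le R'$, with $|\phi'|\le1$. Here $R'>R$. By (3.3), (3.4) and $Bw=0$,
$$
\int\langle\mathcal Jw,w\rangle\phi^2e^f
\le-\int\big(\phi^2|Dw|^2+2\phi\phi'\langle Dw,w\rangle+\phi^2|w|^2\big)e^f
\le\int(\phi'^2-\phi^2)|w|^2e^f .
$$
By (4.2), $\int\phi'^2|w|^2e^f\le\epsilon$, where $\epsilon$ is independent of $(z,t)$ and tends to $0$ as $R'\to\infty$. So the bounded function $h(z,t)=\int\phi^2|w|^2e^f$ satisfies $t(\partial_t-\Delta_z)h\le2\epsilon-2h$. Equivalently,
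$$
(\partial_t-\Delta_z)\big(t^2(h-\epsilon)\big)\le0 .
$$
The maximum principle on $\mathbb R^{n-1}$ gives $h\le\epsilon$. Letting $R'\to\infty$, we conclude that $w=0$. ∎

For uniqueness we use two further results. The first is Huisken's monotonicity formula [6], which holds for regular flows because the boundary terms cancel [17]. It says that the Gaussian ratio
$$
\int_{\Sigma_s}(4\pi(t-s))^{-n/2}e^{-|y-x|^2/4(t-s)}\,d\mathcal H^n(y) \tag{4.3}
$$
is nonincreasing in $s<t$. As $s\uparrow t$, it tends to $1$ for $x\in\Sigma_t\setminus E_t$ and to $\frac32$ for $x\in E_t$.

The second is White's local regularity theorem [20]. There is an $\epsilon_0(n,d)>0$ with the following property. If a smooth proper flow without boundary in an open set of space-time has Gaussian ratios at most $1+\epsilon_0$ there, then $A$ and its derivatives are bounded on compact subsets, by constants independent of the flow.

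**Proof of Theorem 1.1.**

*Step 1 (An approximate flow).* Take a tubular neighbourhood of $E$ of small radius $r_0$. In the normal disc at $z$, the cluster $\Sigma_0$ consists of curves
$$
z+r\,\omega_b(r),\qquad0\le r\le r_0,
$$
one for each $b$ over $z$. Here $\omega_b(r)$ is a unit vector, smooth in $(b,r)$, with $\omega_b(0)=\omega_b$.

By Lemmas 3.1 and 3.3 and compactness, there is an $R$ such that the part of $\mathcal N_z$ in $\{|x|\ge R\}$ consists of the curves $\rho\,\omega_b+\eta_b(\rho)$, $\rho\geq R$. The functions $\eta_b$ and all their derivatives in $(b,\rho)$ are $O(e^{-\rho^2/5})$.

Choose smooth cut-off functions with $\chi_0=1$ on $[0,r_0/3]$, $\chi_0=0$ on $[r_0/2,\infty)$, $\chi_1=0$ on $[0,R+1]$ and $\chi_1=1$ on $[R+2,\infty)$. Let $\bar\Sigma_t=\Sigma_0$ outside the tube. In the normal disc at $z$, let it consist of $z+\sqrt t\,(\mathcal N_z\cap\{|x|\le R\})$ and the curves
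$$
z+r\omega_b+\chi_1(r/\sqrt t)\,r\,(\omega_b(r)-\omega_b)+\chi_0(r)\sqrt t\,\eta_b(r/\sqrt t),\qquad R\sqrt t\le r\le r_0. \tag{4.4}
$$
The pieces fit smoothly. To parametrise over a fixed manifold, follow a vector field tangent to the space-time track with time component one, chosen near the new edges to generate the dilations of the normal discs.

*Step 2 (Blow-ups and existence).* Let $p_j\in\mathbb R^d$ and $\lambda_j\downarrow0$. After passing to a subsequence, one of three cases occurs.

*Case 1: $\operatorname{dist}(p_j,E)=O(\lambda_j)$.* Up to a convergent translation we may take $p_j=z_j\in E$, with $z_j\to z$. After rescaling, the edge and its normal spaces are flat up to $O(\lambda_j)$ on compact sets. The variation of the expanders along the edge, and the term containing $\chi_1$, are also $O(\lambda_j)$. These bounds hold with all derivatives. The limit is $T_zE+\sqrt t\,\mathcal N_z$.

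*Case 2: $\operatorname{dist}(p_j,\Sigma_0)=O(\lambda_j)$ and $\operatorname{dist}(p_j,E)/\lambda_j\to\infty$.* Since the conormals are distinct, only one sheet stays at bounded rescaled distance. A subsequence of the rescalings of $\Sigma_0$ converges to a plane $\Pi$. Locally $\chi_1=1$ for large $j$, and the rescaled term containing $\eta_b$ tends to zero. The limit is the static plane $\Pi$.

*Case 3: $\operatorname{dist}(p_j,\Sigma_0)/\lambda_j\to\infty$.* The limit is empty, because $\bar\Sigma_t$ lies within distance $C\sqrt t$ of $\Sigma_0$.

As in Step 5 of Section 2, it follows that $\bar\Sigma_t$ is a triple cluster for small $t$. By Proposition 4.1, Theorem 1.2 applies and gives a regular flow $\Sigma_t$ with the same blow-ups. Case 1 is property (b). The bound on $A$ follows from (2.4) and the uniform charts.

The clusters $\bar\Sigma_t$ converge smoothly to $\Sigma_0$ away from $E$, and their area within distance $\delta$ of $E$ is at most $C(\delta+\sqrt t)$. By (2.4), $\Gamma u$ and its gradient tend uniformly to zero. This proves (a).

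*Step 3 (The rate).* We show that $\varepsilon(T)\le C\sqrt T$. Consider a rescaled chart at time $\lambda^2$, at a point with $r=\lambda\rho_*$.

If $\rho_*$ is bounded, the family is $O(\lambda)$-close to an exact flow by Case 1. If $r\ge r_0/4$, or the point is outside the tube, it is $O(\lambda)$-close to a static plane. In the remaining region it is $O(\lambda)$-close to
$$
(y,\rho,t)\mapsto\mathcal A(y,\rho)+\sqrt t\,\eta_b(\rho/\sqrt t),\qquad y\in T_zE .
$$
Here $b$ is fixed and $\mathcal A$ is affine, with linear part within $O(\lambda\rho_*)$ of $y+\rho\omega_b$.

For this map, the defect $(\partial_tX)^\perp-H$ vanishes when the linear part is exactly $y+\rho\omega_b$. It also vanishes for every $\mathcal A$ when $\eta_b$ is replaced by zero. Its derivative with respect to $\mathcal A$ is therefore controlled by derivatives of the term containing $\eta_b$, which are $O(\rho_*^{-1})$. Hence the defect and its derivatives are $O(\lambda)$ here as well.

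Now (2.4) gives $|\Gamma u|\le Ct$, which proves the assertion about $E_t$.

*Step 4 (Uniqueness).* Let $\Sigma'$ be a regular flow satisfying (a) and (b). By Theorem 1.2, it suffices to show that it has the blow-ups found in Step 2. Case 1 is (b).

By (a), the ratios (4.3) of $\Sigma'$ are bounded by the corresponding integral over $\Sigma_0$ at $s=0$. Since $\Sigma_0$ has bounded area ratios, this integral is at most $C\exp(-\operatorname{dist}(x,\Sigma_0)^2/8t)$. Hence, for some $K>1$,
$$
\operatorname{dist}(x,\Sigma_0)\le K\sqrt t\qquad\text{for }x\in\Sigma'_t. \tag{4.5}
$$
This settles Case 3.

In Case 2, the rescaled ratios centred at $(x,t)$ are at most
$$
\exp(-\operatorname{dist}(x,\Pi)^2/4t)+o(1),
$$
locally uniformly in $\mathbb R^d\times(0,\infty)$. So compact sets eventually contain no edge points. By White's theorem a subsequence converges smoothly. The same bound shows that the limit has multiplicity one and lies in $\Pi$. Its space-time track is open and closed in $\Pi\times(0,\infty)$. Thus it is the static plane or it is empty.

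To exclude the empty limit, consider the continuous function
$$
\mu(p,\lambda)=\lambda^{-1}\operatorname{dist}(p,\Sigma'_{\lambda^2}),\qquad p\in\Sigma_0\setminus E,\quad0<\lambda\le\delta\operatorname{dist}(p,E).
$$
By the alternative just proved, for small $\delta$ it takes no value in $[1,K]$. If $p$ is restricted to a component $W$ of $\Sigma_0\setminus E$, its domain is connected. So either $\mu<1$ on this whole domain, or $\mu>K$ on it.

Fix $p\in W$. By (a) there are points of $\Sigma'_t$ tending to $p$. By (4.5) they lie within $K\sqrt t$ of points $p_t\in W$, and $p_t\to p$. Then $\mu(p_t,\sqrt t)\le K$ for small $t$. Hence $\mu<1$, and the limit in Case 2 is not empty. ∎

## 5. Application: Arbitrary angles and higher multiplicities

By (3.2), the metric $e^{2f}dx^2$ has no conjugate points. By the Cartan–Hadamard theorem, expanding curves are therefore embedded, and two distinct complete ones meet at most once. For $m=2$, the second part of the next lemma is the theorem of Schnürer and Schulze [16].

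**Lemma 5.1.** *Any two distinct directions in $\mathbb R^m$ are the asymptotic directions of exactly one complete expanding curve. Any three distinct directions are those of exactly one expander with one junction.*

*Proof.* Expanding curves through the origin are straight lines. By Lemma 3.1, a complete expanding curve at distance $s>0$ from the origin is planar, and its ends make the angle $2\Psi(s,\pi/2)$. This takes each value in $(0,\pi)$ exactly once, which proves the first assertion.

Fix $x\in\mathbb R^m$, and send each unit vector $\tau$ to the asymptotic direction $\omega$ of the half-line with initial data $(x,\tau)$. By the proof of Lemma 3.3, this is a local diffeomorphism of $S^{m-1}$. It is the identity for $x=0$, so it always has degree one and is a diffeomorphism. Denote its inverse by $\tau(x,\omega)$. The junctions we seek are the zeros of the smooth field
$$
G(x)=\sum_{i=1}^3\tau(x,\omega_i).
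$$

Let $|x|$ be large and $\langle\tau,x\rangle\ge-|x|/2$. We claim that $\omega$ is close to $x/|x|$. If $\langle\tau,x\rangle\ge0$, the angle between them is at most $\Psi(|x|,\pi/2)$. Otherwise $c\ge\frac34|x|^2e^{|x|^2/2}$. The distance $s$ of the complete curve from the origin satisfies $s^2e^{s^2/2}=c$, so it is large, and the angle is at most $2\Psi(s,\pi/2)$. This proves the claim.

Since the $\omega_i$ are distinct, for large $|x|$ at least two of the three tangents satisfy $\langle\tau,x\rangle<-|x|/2$. Hence $\langle G(x),x\rangle<0$, and $G$ has degree $(-1)^m$ on large balls. By (3.5), every zero is nondegenerate and has index $(-1)^m$. So there is exactly one zero. The three half-lines issuing from it do not meet again. ∎

**Proof of Theorem 1.3.**

**(i)** Let $\mathcal N_z$ be the expander of Lemma 5.1. It does not depend on a labelling of the sheets or on a normal frame. By uniqueness and Lemma 3.3, it depends smoothly on $z$. Counting ends shows that an expander with two or three ends and at most one junction is of this form.

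**(ii)** On each component of $E$, label the sheets globally. The conormals are distinct points of a circle, so their adjacency relation is constant along the component. Divide them into groups of two or three consecutive ones, and let $\mathcal N_z$ be the union of the expanders which Lemma 5.1 assigns to the groups. It remains to show that different groups give disjoint sets.

Suppose there are at least two groups, and fix one. Take a complete expanding curve $\ell$ with ends in the two gaps adjacent to this group. It divides the plane into two open regions. One of them, $W$, contains the far ends of this group and of no other. It suffices to show that the expander of each group lies in the region containing its far ends.

A complete curve with both ends in $W$ lies in $W$, since it meets $\ell$ at most once, and then transversally. Consider next three half-lines with junction $x$ and ends in $W$. If $x\notin\overline W$, all three meet $\ell$. Let $y$ run along $\ell$. The initial directions of the geodesics from $x$ to $y$ form a connected arc of the circle. This arc contains no antipodal pair, since no geodesic meets $\ell$ twice. It therefore cannot contain three unit vectors summing to zero.

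If $x\in\ell$, all three tangents point strictly into $W$, which is again impossible. Thus $x\in W$, and the half-lines stay in $W$. The same reasoning applies on the other side of $\ell$.

**(iii)** Cutting the two hypersurfaces along their intersection gives a cluster of multiplicity four. Suppose that $\vartheta<2\pi/3$ on $E$. Let $v_z$ be the unit bisector of the sector of $\Omega_1\cap\Omega_2$ in $(T_zE)^\perp$. By Lemma 3.1 there is a unique $s(z)>0$ with
$$
\Psi(s(z),\pi/3)=\vartheta(z)/2,
$$
and it is continuous in $z$.

Take the straight segment joining the points $\pm s(z)v_z$. At each end attach the two expanding half-lines whose tangents make the angle $\pi/3$ with the outward radial direction. Their asymptotic directions are the four conormals. Apart from their initial points, they lie in four different open quadrants determined by $v_z$. We obtain a resolution by connected expanders.

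If $\vartheta>\pi/3$ on $E$, apply this construction to the sector of $\Omega_1\setminus\overline{\Omega}_2$, whose angle is $\pi-\vartheta$. When both constructions apply, their junctions lie on perpendicular lines. By Theorem 1.1(b), the two flows are different. ∎

**Remark 5.2.** Let $\mathcal N$ be any expander, possibly with loops. Suppose that, in some orthonormal normal frame along $E$, the conormals stay sufficiently close to the asymptotic directions of $\mathcal N$. Lemma 3.3 then gives a resolution of the same combinatorial type as $\mathcal N$, and Theorem 1.1 gives the corresponding flow.
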